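\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}

\title[Sharp constants in Lipschitz estimates]{Sharp constants in weak type and $L_p$ commutator and Lipschitz estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X,Y$ be self-adjoint elements of a semifinite von Neumann algebra $\M$ and let $f:\mathbb{R}\to\mathbb{C}$ be Lipschitz. We prove the Nazarov--Peller inequality in the form
$$\|f(X)-f(Y)\|_{1,\infty}\leq2\sqrt2\,\|f'\|_\infty\|X-Y\|_1,$$
and we show that for the equivalent two-sided weak $L_1$ quasi-norm the best constant is exactly $2$. For $1<p<\infty$ we prove
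$$\|f(X)-f(Y)\|_p\leq\max\Big\{p-1,\frac1{p-1}\Big\}\|f'\|_\infty\|X-Y\|_p.$$
This constant is also best possible, and it equals the UMD constant of $L_p(\M)$. Finally, we obtain the weak type estimate for commuting $d$-tuples with a constant independent of $d$.
\end{abstract}

\maketitle

\section{Introduction}

For $1<p<\infty$, let $C_p$ be the least constant such that, in the Schatten class $L_p(H)$,
\begin{equation}\label{strong}
\|f(X)-f(Y)\|_p\leq C_p\|f'\|_\infty\|X-Y\|_p
\end{equation}
for all Lipschitz $f:\mathbb{R}\to\mathbb{C}$ and all self-adjoint $X,Y\in B(H)$. The subject goes back to a question of M.G. Krein about the case $p=1$, which Y.B. Farforovskaya \cite{Far} answered in the negative. At both endpoints even the absolute value is a counterexample \cite{Davies,Kato}. D. Potapov and F. Sukochev \cite{PS} proved that $C_p$ is finite, and its order of growth $C_p\simeq p^2/(p-1)$ was found in \cite{CMPS}. The substitute at $p=1$,
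\begin{equation}\label{weak}
\|f(X)-f(Y)\|_{1,\infty}\leq c_{abs}\|f'\|_\infty\|X-Y\|_1,
\end{equation}
was conjectured by F. Nazarov and V. Peller \cite{NP}. It was proved by M. Caspers, D. Potapov, F. Sukochev and D. Zanin \cite{CPSZ}, using the non-commutative Calder\'on--Zygmund theory of J. Parcet \cite{Parcet}.

Both inequalities have since been generalised. In \cite{CSZ}, \eqref{weak} was extended to commuting $d$-tuples, with a constant depending on $d$. The H\"ormander--Mikhlin theorem for Schur multipliers \cite{CGPT} contains \eqref{strong}, and its weak type endpoint was recently established by Y. Tian \cite{Tian}. These results do not identify the constants. To our knowledge, $C_p$ was not known for any $p\neq2$, and no form of \eqref{weak} was known with its best constant.

\vspace{0.3cm}

This paper determines these constants. At the endpoint we use, next to $\|\cdot\|_{1,\infty}$, the two-sided quasi-norm familiar from non-commutative maximal inequalities. In a semifinite von Neumann algebra $(\M,\tau)$ it is given by
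$$\|x\|^\circ_{1,\infty}=\sup_{t>0}t\,n^\circ(t,x),\qquad n^\circ(t,x)=\inf\{\tau(1-e):\ \|exe\|_\infty\leq t\},$$
where $e$ runs over the projections of $\M$. The two quasi-norms agree if $\M$ is commutative, and in general $\|x\|^\circ_{1,\infty}\leq\|x\|_{1,\infty}\leq2\|x\|^\circ_{1,\infty}$. We state the results for double operator integrals. Optimality always refers to constants valid in every $\M$, and is witnessed by matrices and real functions.

\begin{thm}\label{weak thm}
Let $A$ be a self-adjoint operator affiliated with $\M$, let $f:\mathbb{R}\to\mathbb{C}$ be Lipschitz and let $V\in(L_1\cap L_2)(\M)$. Then
\begin{align}
\|T^{A,A}_{f^{[1]}}(V)\|_{1,\infty}&\leq2\sqrt2\,\|f'\|_\infty\|V\|_1,\label{main1}\\
\|T^{A,A}_{f^{[1]}}(V)\|^\circ_{1,\infty}&\leq2\,\|f'\|_\infty\|V\|_1\qquad\text{if }V=V^*.\label{main2}
\end{align}
The constant in \eqref{main2} is best possible. The constant in \eqref{main1} cannot be replaced by a number below $36/17$.
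\end{thm}

\begin{thm}\label{strong thm}
Let $1<p<\infty$ and $p^*=\max\{p,p/(p-1)\}$. For $A$ and $f$ as above,
\begin{equation}\label{main3}
\|T^{A,A}_{f^{[1]}}(V)\|_p\leq(p^*-1)\|f'\|_\infty\|V\|_p,\quad V\in(L_p\cap L_2)(\M).
\end{equation}
The constant is best possible, and $C_p=p^*-1$.
\end{thm}

The commutator and Lipschitz estimates hold with the same constants (Theorem \ref{final}). For example, if $f$ is real, the $k$-th largest positive eigenvalue of $f(X)-f(Y)\in B(H)$ satisfies
\begin{equation}\label{eigen}
\lambda_k(f(X)-f(Y))\leq\frac2k\|f'\|_\infty\|X-Y\|_1.
\end{equation}
For odd $k$ the exact factor is $2/(k+1)$. For monotone $f$ it is $1/k$, as for linear functions.

The numbers $2$ and $p^*-1$ are D.L. Burkholder's constants for scalar martingale transforms \cite{Burk}, so one might expect $2$ in \eqref{main1} too. Theorem \ref{weak thm} shows that this is false. We do not determine the best constant in \eqref{main1}, which lies between $2.11$ and $2.83$.

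Our last result removes the dimension from the theorem of \cite{CSZ}. For $x=(x_1,\dots,x_d)$, put $\|x\|_c=\|(\sum_jx_j^*x_j)^{1/2}\|_1$ and $\|x\|_r=\|(\sum_jx_jx_j^*)^{1/2}\|_1$.

\begin{thm}\label{tuple thm}
Let $f:\mathbb{R}^d\to\mathbb{C}$ be $1$-Lipschitz for the Euclidean distance. Let each of $\mathbf A,\mathbf X,\mathbf Y$ be a commuting $d$-tuple of self-adjoint elements of $\M$. If $B\in\M$ and $x_j=[A_j,B]\in L_1(\M)$, then
$$\|[f(\mathbf A),B]\|_{1,\infty}\leq2\sqrt2\,(\|x\|_c+\|x\|_r).$$
If $X_j-Y_j\in L_1(\M)$, then
$$\|f(\mathbf X)-f(\mathbf Y)\|_{1,\infty}\leq4\sqrt2\,\Big\|\Big(\sum_{j=1}^d(X_j-Y_j)^2\Big)^{1/2}\Big\|_1.$$
\end{thm}

In \cite{CSZ} the last right-hand side is $c(d)\max_j\|X_j-Y_j\|_1$. Theorem \ref{tuple thm} gives $c(d)\leq4\sqrt2\,d$. This order is optimal, since $X_j=e_{jj}$, $Y_j=0$ and $f=|\cdot|$ give $c(d)\geq d$.

\vspace{0.3cm}

The weak type proofs adapt the obstacle decomposition with which Y. Ouyang, D. Spector and C. Stockdale \cite{OSS} obtained a dimension-free bound for the Riesz transforms. Its abstract commutative versions \cite{BHV,Ouh} go back to Br\'ezis and Strauss \cite{BS}, and the centring at a constant $c$ in Proposition \ref{weak prop} appears for functions in \cite{BHV}. Here the generator is the derivation $i[A,\cdot]$, and small support becomes small rank. Splitting into a low rank part and a Hilbert--Schmidt part is also the scheme of \cite{NP,Tian}.

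For Theorem \ref{strong thm} we write $T^{A,A}_{f^{[1]}}$ as an average of martingale transforms, and we prove that the UMD constant of $L_p(\M)$ is $p^*-1$ (Theorem \ref{umd}). The order of this constant was found by N. Randrianantoanina \cite{Ran}. We use Burkholder's method of special functions. Our function is an infimum over pairs of contractions, which play the role of Cuculescu's projections \cite{Cuc}.

\section{Preliminaries}

\subsection{General notation}
Throughout, $\tau$ is a faithful normal semifinite trace on $\M$, and matrix algebras carry the standard trace. For a $\tau$-measurable operator $x$, we write $\mu(x)$ for its singular value function and set
$$n(t,x)=\tau(E_{|x|}(t,\infty)),\qquad\rk(x)=n(0,x).$$
We use the following standard facts \cite{FK}. One has $n(s+t,x+y)\leq n(s,x)+n(t,y)$ for $s,t\geq0$, as well as $t^2n(t,x)\leq\|x\|_2^2$ and $\rk(axb)\leq\rk(x)$. If $F$ is continuous and increasing on $[0,\infty)$, $F(0)=0$ and $s\mapsto F(e^s)$ is convex, then \cite[Theorem 4.2]{FK}
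\begin{equation}\label{horn}
\tau(F(|xy|))\leq\int_0^\infty F(\mu(s,x)\mu(s,y))\,ds,\quad x,y\in L_2(\M).
\end{equation}
Taking $F(s)=s$ gives
\begin{equation}\label{rearr}
|\tau(x^*y)|\leq\int_0^\infty\mu(s,x)\mu(s,y)\,ds,\qquad\|\mu(x)-\mu(y)\|_2\leq\|x-y\|_2.
\end{equation}

\subsection{Weak $L_1$ quasi-norms}
Recall that $\|x\|_{1,\infty}=\sup_{t>0}t\mu(t,x)=\sup_{t>0}t\,n(t,x)$.

\begin{lem}\label{counting}
Let $x$ be $\tau$-measurable, let $q\in\M$ be a projection and let $t>0$.
\begin{enumerate}[{\rm(i)}]
\item $n^\circ(t,x)\leq\tau(1-q)+n(t,qxq)$.
\item $n^\circ(t,x)\leq n(t,x)\leq2n^\circ(t,x)$. If $x=x^*$, then $\tau(E_x(t,\infty))\leq n^\circ(t,x)$.
\item $n^\circ(t,qxq)\leq n^\circ(t,x)$, where the left-hand side is computed in $q\M q$.
\item Let $x_j\to x$ in $L_2(\M)$ and let $\phi$ be continuous on $(0,\infty)$. If $n^\circ(\cdot,x_j)\leq\phi$ for all $j$, then $n^\circ(\cdot,x)\leq\phi$. The same holds for $n$.
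\end{enumerate}
\end{lem}
\begin{proof}
For (i), take $e=q-E_{|qxq|}(t,\infty)$. The case $q=1$ gives $n^\circ\leq n$. Now let $\|exe\|_\infty\leq t$. The operator $x-exe=(1-e)x+ex(1-e)$ has rank at most $2\tau(1-e)$. If $x=x^*$, then $E_x(t,\infty)\wedge e=0$. This proves (ii). For (iii), use the projection $e\wedge q$ and the inequality $\tau(q-e\wedge q)\leq\tau(1-e)$. Finally, intersecting projections shows that
$$n^\circ(t,x)\leq n^\circ(s,x_j)+n^\circ(t-s,x-x_j)\leq\phi(s)+(t-s)^{-2}\|x-x_j\|_2^2$$
for $0<s<t$. The same inequalities hold for $n$, and (iv) follows.
\end{proof}

\subsection{Double operator integrals}
Let $A$ be a self-adjoint operator affiliated with $\M$. Left and right multiplication by the spectral projections of $A$ are commuting spectral measures on $L_2(\M)$. The integral of a bounded Borel function $\xi(\alpha,\beta)$ against their product is denoted by $T_\xi^{A,A}$, or $T_\xi$; see \cite{PSW}. The map $\xi\mapsto T_\xi$ is a $*$-homomorphism into $B(L_2(\M))$, and it takes bounded pointwise convergence to strong convergence. For bounded $A$, only the values of $\xi$ on ${\rm spec}(A)^2$ matter. The same definition applies to commuting tuples, with $\alpha,\beta\in\mathbb{R}^d$. As in \cite{CPSZ},
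$$f^{[1]}(\alpha,\beta)=\frac{f(\alpha)-f(\beta)}{\alpha-\beta}\quad(\alpha\neq\beta),\qquad f^{[1]}(\alpha,\alpha)=0.$$
For bounded $A$ and $B\in L_2(\M)$ we have $T_{f^{[1]}}([A,B])=[f(A),B]$. The next lemma extends such identities to bounded $B$.

\begin{lem}\label{extension}
Let $1<p<\infty$, let $\mathbf A$ be a commuting self-adjoint $d$-tuple in $\M$ and let $f$ be continuous on $\mathbb{R}^d$. Let $T:L_p(\M)^d\to L_p(\M)$ be a bounded linear map such that $T(([A_j,B])_j)=[f(\mathbf A),B]$ for all $B\in L_p(\M)$. Then this identity holds for every $B\in\M$ with $[A_j,B]\in L_p(\M)$, $1\leq j\leq d$.
\end{lem}
\begin{proof}
Put $x_j=[A_j,B]$ and $U_s=\exp(i\sum_js_jA_j)$, $s\in\mathbb{R}^d$. Let $G_m$ be the centred Gaussian density with covariance $m$ times the identity, and let $B_m=\int U_sBU_s^*G_m(s)\,ds$. Since
$$U_sBU_s^*-B=i\int_0^1U_{\theta s}\Big(\sum_js_jx_j\Big)U_{\theta s}^*\,d\theta,$$
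we have $B-B_m\in L_p(\M)$. Also $\|[A_j,B_m]\|_p\leq\|x_j\|_p$, while integration by parts gives $\|[A_j,B_m]\|_\infty\leq\|B\|_\infty\|\partial_jG_m\|_1\to0$. Hence $[A_j,B_m]\to0$ weakly in $L_p(\M)$. Approximating $f$ by polynomials, we also get $\|[f(\mathbf A),B_m]\|_\infty\to0$. Thus $[f(\mathbf A),B-B_m]$ tends to $T(x)$ weakly in $L_p(\M)$, and to $[f(\mathbf A),B]$ in the operator norm. Pairing with $L_1(\M)\cap\M$ shows that the limits agree.
\end{proof}

\section{A rising sun lemma and the weak type estimate}

F. Riesz's rising sun lemma writes a positive integrable function as a bounded function plus the derivative of a function with small support. The following is an operator analogue.

\begin{lem}\label{sun}
Let $A=A^*\in\M$, $V\in(L_1\cap L_2)(\M)$ and $h,\varepsilon>0$. There exists $u\in L_2(\M)$, with polar decomposition $u=\sigma|u|$, such that
$$V=g+\varepsilon u+i[A,u],\qquad g=h\sigma+g_0,\qquad g_0=q_lVq_r,$$
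where $q_l=1-\sigma\sigma^*$ and $q_r=1-\sigma^*\sigma$, and such that
\begin{equation}\label{budget}
\|g_0\|_\infty\leq h,\qquad h\rk(u)+\|g_0\|_1\leq\|V\|_1.
\end{equation}
If $V$ is self-adjoint, then so is $u$.
\end{lem}
\begin{proof}
For $\theta>0$ and $z\in L_2(\M)$ with polar decomposition $z=v|z|$, set $S_\theta(z)=v(|z|-\theta)_+$. The operator $w=S_\theta(z)$ has $\rk(w)<\infty$, so it lies in $L_1(\M)$. The remainder $k=z-w$ satisfies $\|k\|_\infty\leq\theta$ and $\tau(k^*w)=\theta\|w\|_1$. If $z'=w'+k'$ is a second such splitting, it follows that $\re\tau((k-k')^*(w-w'))\geq0$. Hence $\|w-w'\|_2\leq\|z-z'\|_2$.

Let $\mathcal L=\varepsilon+i[A,\cdot]$. The operator $i[A,\cdot]$ is bounded and skew-adjoint on $L_2(\M)$, so $\|1-\eta\mathcal L\|<1$ for some small $\eta>0$. Therefore
$$u\mapsto S_{\eta h}(u+\eta(V-\mathcal Lu))$$
is a strict contraction of $L_2(\M)$. Let $u$ be its fixed point. If $V=V^*$, the map preserves self-adjointness, and so $u=u^*$.

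Put $g=V-\mathcal Lu$ and $z=u+\eta g=v|z|$. Then $\sigma=vE_{|z|}(\eta h,\infty)$ and $\eta g=v\min\{|z|,\eta h\}$. Thus $g=h\sigma+g_0$, where $g_0=q_lgq_r$ and $\|g_0\|_\infty\leq h$. Since $q_lu=uq_r=0$, we have $q_l(\mathcal Lu)q_r=0$, that is, $g_0=q_lVq_r$.

The number $\tau(\sigma^*[A,u])=\tau(A|u^*|)-\tau(A|u|)$ is real. Consequently,
$$\re\tau(\sigma^*V)=h\rk(u)+\varepsilon\|u\|_1.$$
If $g_0=\sigma_0|g_0|$ is the polar decomposition, then $\tau(\sigma_0^*V)=\|g_0\|_1$. As $\sigma+\sigma_0$ is a partial isometry, adding these two equalities gives \eqref{budget}.
\end{proof}

\begin{prop}\label{weak prop}
Let $A$ be a self-adjoint operator affiliated with $\M$, let $\|f'\|_\infty\leq1$, let $c\in\mathbb{C}$ with $|c|\leq1$ and let $V\in(L_1\cap L_2)(\M)$. Put $y=cV+T^{A,A}_{f^{[1]}}(V)$.
\begin{enumerate}[{\rm(i)}]
\item $\|y\|_{1,\infty}\leq2\sqrt2\,\|V\|_1$.
\item If $V=V^*$, then $\|y\|^\circ_{1,\infty}\leq2\|V\|_1$.
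\item If $V=V^*$, $c=0$ and $\M=B(H)$, then for all integers $j\geq0$ and all $t>0$,
$$n^\circ(t,y)\leq j+\frac{\|V\|_1^2}{(j+1)t^2}.$$
\end{enumerate}
\end{prop}
\begin{proof}
{\bf Step 1.} Let $e_m=E_A([-m,m])$ and $V_m=e_mVe_m$. Then $V_m\to V$ in $L_2(\M)$ and $\|V_m\|_1\leq\|V\|_1$. Moreover, $T^{A,A}_{f^{[1]}}(V_m)$ does not change if $A$ is replaced by $Ae_m$. By Lemma \ref{counting}(iv), we may assume that $A$ is bounded. The functions
$$\xi_\varepsilon(\alpha,\beta)=\frac{i(f(\alpha)-f(\beta))}{\varepsilon+i(\alpha-\beta)}$$
are bounded by $1$ and tend to $f^{[1]}$ everywhere as $\varepsilon\downarrow0$. By the same lemma, it suffices to prove the estimates for $y_\varepsilon=cV+T_{\xi_\varepsilon}(V)$.

{\bf Step 2.} Apply Lemma \ref{sun} with a level $h$ to be chosen. Put $\rho=\rk(u)$ and $z=q_ly_\varepsilon q_r$. Since $\rk(y_\varepsilon-z)\leq2\rho$, and since $q_l=q_r$ for self-adjoint $V$, we have
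\begin{equation}\label{ranks}
n(t,y_\varepsilon)\leq2\rho+n(t,z),\qquad n^\circ(t,y_\varepsilon)\leq\rho+n(t,z)\quad\text{if }V=V^*.
\end{equation}
By the choice of $\xi_\varepsilon$,
$$y_\varepsilon=cV+T_{\xi_\varepsilon}(g)+i[f(A),u].$$
The commutator vanishes between $q_l$ and $q_r$. Hence $z=cg_0+q_lT_{\xi_\varepsilon}(g)q_r$ and
\begin{equation}\label{energy}
\|z-cg_0\|_2^2\leq\|g\|_2^2=h^2\rho+\|g_0\|_2^2\leq h\|V\|_1.
\end{equation}
In case (iii), take $h>\|V\|_1/(j+1)$. The integer $\rho$ is then at most $j$, so $n^\circ(t,y_\varepsilon)\leq j+h\|V\|_1/t^2$. Letting $h$ decrease to $\|V\|_1/(j+1)$ proves (iii).

{\bf Step 3.} Let $h\geq t$. For $a\geq0$ and $0\leq b\leq h$, we have
$$t^2\chi_{(t,\infty)}(a)\leq(a-b)_+^2-b^2+2hb.$$
Indeed, the right-hand side is at least $hb$, which settles the cases $a\leq t$ and $b\geq t$. If $b<t<a$, it is at least $t^2+2(h-t)b$. We integrate this inequality with $a=\mu(s,z)$ and $b=\mu(s,g_0)$. Since $(a-b)_+\leq|a-|c|b|$, \eqref{rearr} and \eqref{energy} give
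$$t^2n(t,z)\leq h^2\rho+2h\|g_0\|_1.$$
For $\kappa\in\{1,2\}$ and $h=\sqrt\kappa\,t$, it follows from \eqref{budget} that
$$t^2(\kappa\rho+n(t,z))\leq2h(h\rho+\|g_0\|_1)\leq2\sqrt\kappa\,t\|V\|_1.$$
Together with \eqref{ranks}, this proves (i) and (ii).
\end{proof}

\section{Martingale transforms and the $L_p$ estimate}

\begin{thm}\label{umd}
Let $1<p<\infty$ and let $x_0,\dots,x_m$ be an $L_p(\M)$-valued martingale on a finite probability space. Put $x_{-1}=0$. If $\zeta_0,\dots,\zeta_m\in\mathbb{C}$ and $|\zeta_k|\leq1$, then
$$\mathbb{E}\Big\|\sum_{k=0}^m\zeta_k(x_k-x_{k-1})\Big\|_p^p\leq(p^*-1)^p\,\mathbb{E}\|x_m\|_p^p.$$
\end{thm}

The constant is optimal already for scalars \cite{Burk}. So the UMD constant of every non-zero $L_p(\M)$, with exponent $p$, equals $p^*-1$.

\subsection{A Burkholder function for operators}
In this subsection $\tau(1)<\infty$ and $\delta>0$ is fixed. Let $\mathcal D$ be the convex set of all $z=(P,Q,x,y)\in\M^4$ such that
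$$\begin{pmatrix}P&x\\x^*&Q\end{pmatrix}\geq0.$$
For $z\in\mathcal D$ and $u,v\in\M$, we have
\begin{equation}\label{corner}
2\|uxv\|_1\leq\tau(u^*uP)+\tau(vv^*Q).
\end{equation}
To see this, let $uxv=\sigma|uxv|$ be the polar decomposition. Multiply the matrix by the row $(\sigma^*u,-v^*)$ on the left and by its adjoint on the right, and take the trace.

A {\it weight} is a pair $w=(l,r)$ of invertible contractions in $\M$. We set
$$D(w)=-2\tau(\log|l|)-2\tau(\log|r|),$$
$$\Lambda_w(z)=\|lyr\|_2^2-\|lxr\|_2^2+D(w)-(2+\delta)\,\tau\big((1-l^*l)P+(1-rr^*)Q\big),$$
and
$$U(z)=\inf\{\Lambda_w(z):\ \|lxr\|_\infty\leq1\},\quad z\in\mathcal D.$$
Small scalars satisfy the constraint, so $U<\infty$. Also $U>-\infty$, because $D\geq0$ and $\|lxr\|_2^2\leq\tau(1)$ under the constraint. We shall use the multiplicativity of the Fuglede--Kadison determinant \cite{FuK}: $\tau(\log|uv|)=\tau(\log|u|)+\tau(\log|v|)$ for invertible $u,v\in\M$.

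The key point is that the constraint can be relaxed slightly without changing $U$.

\begin{lem}\label{relax}
If $z\in\mathcal D$ and $w=(l,r)$ is a weight with $\|lxr\|_\infty\leq1+\delta$, then $U(z)\leq\Lambda_w(z)$.
\end{lem}
\begin{proof}
Put $S=lxr$, $M=\max\{|S|,1\}$ and $\widetilde M=\max\{|S^*|,1\}$. For continuous $\phi$ we have $\phi(\widetilde M)S=S\phi(M)$ and $\tau(\phi(\widetilde M))=\tau(\phi(M))$. Consider the weight $w'=(l',r')$, where
$$l'=\widetilde M^{-1/2}l,\qquad r'=rM^{-1/2}.$$
Then $l'xr'=SM^{-1}$ is a contraction, so $U(z)\leq\Lambda_{w'}(z)$. Furthermore, $\|l'yr'\|_2\leq\|lyr\|_2$ and
$$\|lxr\|_2^2-\|l'xr'\|_2^2=\tau(M^2-1),\qquad D(w')-D(w)=2\tau(\log M).$$
Let $u=(1-\widetilde M^{-1})^{1/2}l$ and $v=r(1-M^{-1})^{1/2}$. Then
$$l^*l-l'^*l'=u^*u,\qquad rr^*-r'r'^*=vv^*,\qquad\|uxv\|_1=\|S(1-M^{-1})\|_1=\tau(M-1).$$
By \eqref{corner} and the inequality $\log M\leq M-1$,
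\begin{align*}
\Lambda_{w'}(z)-\Lambda_w(z)&\leq\tau\big(M^2-1+2\log M-(4+2\delta)(M-1)\big)\\
&\leq\tau\big((M-1)(M-1-2\delta)\big).
\end{align*}
The last expression is non-positive, since $1\leq M\leq1+\delta$.
\end{proof}

\begin{lem}\label{concave}
Let $|\zeta|\leq1$ and $y_0\in\M$. The function $U$ is concave on the convex set $\{z\in\mathcal D:\ y=y_0+\zeta x\}$. If $y=\zeta x$, then $U(z)\leq0$.
\end{lem}
\begin{proof}
Each $\Lambda_w$ is concave on this set, since its quadratic part is $(|\zeta|^2-1)\|lxr\|_2^2$. Take $z',z''$ in the set with $\|x'-x''\|_\infty\leq\delta$, and let $z=\theta z'+(1-\theta)z''$, $0\leq\theta\leq1$. If $\|lxr\|_\infty\leq1$, then Lemma \ref{relax} applies to $w$ at both $z'$ and $z''$. Therefore
$$\theta U(z')+(1-\theta)U(z'')\leq\theta\Lambda_w(z')+(1-\theta)\Lambda_w(z'')\leq\Lambda_w(z).$$
Taking the infimum over $w$, we see that $U$ is locally concave along every segment in the set. Hence it is concave.

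The function $U$ is even in $(x,y)$. By concavity,
$$U(P,Q,x,\zeta x)\leq U(P,Q,0,0)\leq\Lambda_{(1,1)}(P,Q,0,0)=0.\qedhere$$
\end{proof}

Fix $a,b>0$ with $a+b=1$. Define continuous functions $\Psi,\Theta$ on $[0,\infty)$, vanishing at $0$, by
$$s\Psi'(s)=2\min\{s,b\}^2,\qquad s\Theta'(s)=4\min\{s,a\}-2\min\{s,a\}^2.$$

\begin{lem}\label{majorant}
For every $z\in\mathcal D$, we have
$$U(z)\geq\tau(\Psi(|y|))+\tau(\Theta(|x|))-(2+\delta)\tau(P+Q).$$
\end{lem}
\begin{proof}
Let $(F,\gamma)$ be $(\Psi,b^2)$ or $(\Theta,2a-a^2)$. In both cases $sF'(s)$ is non-decreasing, with values in $[0,2\gamma]$. So $F$ satisfies the hypotheses of \eqref{horn}, and $F(\rho s)\leq F(s)+2\gamma\log\rho$ for $\rho\geq1$.

Let $w=(l,r)$ be a weight and let $v\in\M$. Since $\mu(s,l^{-1})\geq1$ for $s<\tau(1)$, applying \eqref{horn} to $v=l^{-1}(lv)$ gives $\tau(F(|v|))\leq\tau(F(|lv|))-2\gamma\tau(\log|l|)$. Repeating this for $lv=(lvr)r^{-1}$, we obtain
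$$\tau(F(|v|))\leq\tau(F(|lvr|))+\gamma D(w).$$
The two values of $\gamma$ add up to $1$. Also $\Psi(s)\leq s^2$ for all $s$, and $\Theta(s)\leq4s-s^2$ for $s\leq1$. So if $\|lxr\|_\infty\leq1$, then
$$\tau(\Psi(|y|))+\tau(\Theta(|x|))\leq\|lyr\|_2^2-\|lxr\|_2^2+4\|lxr\|_1+D(w).$$
By \eqref{corner}, $4\|lxr\|_1\leq(2+\delta)\tau(l^*lP+rr^*Q)$. The right-hand side above is therefore at most $\Lambda_w(z)+(2+\delta)\tau(P+Q)$.
\end{proof}

\subsection{Proof of Theorem \ref{umd}}
The case $p=2$ follows from orthogonality, and the case $p>2$ follows from the case $p<2$ by duality. So let $1<p<2$. By density, we may assume that the finitely many values of $x_m$ lie in $e\M e$ for a projection $e$ of finite trace. Thus we may assume that $\tau(1)<\infty$ and that $x_m$ is $\M$-valued.

Let $\mathbb{E}_k$ be the conditional expectations of the filtration, and set
$$y_k=\sum_{j\leq k}\zeta_j(x_j-x_{j-1}),\qquad z_k=(\mathbb{E}_k|x_m^*|,\ \mathbb{E}_k|x_m|,\ x_k,\ y_k).$$
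The polar decomposition shows that $z_m\in\mathcal D$, so $(z_k)$ is a $\mathcal D$-valued martingale. Since $y_k-\zeta_kx_k=y_{k-1}-\zeta_kx_{k-1}$, Lemma \ref{concave} gives $\mathbb{E}_{k-1}U(z_k)\leq U(z_{k-1})$ and $U(z_0)\leq0$. Hence $\mathbb{E}U(z_m)\leq0$. Applying Lemma \ref{majorant} and then letting $\delta\downarrow0$, we obtain
\begin{equation}\label{modular}
\mathbb{E}\tau(\Psi(|y_m|))\leq\mathbb{E}\tau(\Phi(|x_m|)),\qquad\Phi(s)=4s-\Theta(s).
\end{equation}
Note that $s\Phi'(s)=4(s-a)_++2\min\{s,a\}^2$. For $F\in\{\Psi,\Phi\}$, we have
$$\int_0^\infty F(s/t)\,t^{p-1}dt=\frac{s^p}p\,I(F),\qquad I(F)=\int_0^\infty F'(t)\,t^{-p}dt,$$
and
$$I(\Psi)=\frac{4b^{2-p}}{p(2-p)},\qquad I(\Phi)=\frac{4a^{1-p}}{p(p-1)}+\frac{4a^{2-p}}{p(2-p)}.$$
Apply \eqref{modular} to the martingale $(x_k/t)$ and integrate against $t^{p-1}dt$. This gives $I(\Psi)\mathbb{E}\|y_m\|_p^p\leq I(\Phi)\mathbb{E}\|x_m\|_p^p$. For $a=(p-1)/p$ and $b=1/p$,
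$$\frac{I(\Phi)}{I(\Psi)}=a^{1-p}b^{p-2}\Big(\frac{2-p}{p-1}+a\Big)=p(p-1)^{1-p}\cdot\frac1{p(p-1)}=(p-1)^{-p}.$$
This completes the proof. \qed

\subsection{Divided differences as averages of martingale transforms}
We cut the spectrum of $A$ at random points. Filtrations by successive block decompositions are also used in \cite{Tian}.

\begin{proof}[Proof of \eqref{main3}]
Let $\|f'\|_\infty\leq1$ and fix a Borel representative of $f'$ bounded by $1$. Let $W\in(L_{p/(p-1)}\cap L_2)(\M)$ with $\|W\|_{p/(p-1)}\leq1$. It suffices to show that
$$|\tau(W^*T_{f^{[1]}}(V))|\leq(p^*-1)\|V\|_p.$$
By the spectral cut-off used in Proposition \ref{weak prop}, we may assume that ${\rm spec}(A)$ lies in a bounded interval $I$ of positive length.

Say that $t$ {\it separates} $(\alpha,\beta)$ if $\min\{\alpha,\beta\}<t\leq\max\{\alpha,\beta\}$. Conjugation by the unitary $u_t=1-2E_A([t,\infty))$ is the double operator integral whose symbol is $-1$ on the pairs separated by $t$, and $1$ elsewhere. Fix $\mathbf t=(t_1,\dots,t_m)\in I^m$. On $\{0,1\}^m$, with the uniform measure and the coordinate filtration, put
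$$u(\omega)=\prod_{k=1}^mu_{t_k}^{\omega_k},\qquad x_m(\omega)=u(\omega)Vu(\omega)^*.$$
Averaging over $\omega_{k+1},\dots,\omega_m$ gives $x_k(\omega)=u(\omega)T_{\chi_k}(V)u(\omega)^*$. Here $\chi_k$ is the indicator of the pairs separated by none of $t_{k+1},\dots,t_m$. Theorem \ref{umd}, with $\zeta_0=0$ and $\zeta_k=f'(t_k)$, yields
$$\|T_{\xi_{\mathbf t}}(V)\|_p\leq(p^*-1)\|V\|_p,\qquad\xi_{\mathbf t}=\sum_{k=1}^mf'(t_k)(\chi_k-\chi_{k-1}).$$

The value $\xi_{\mathbf t}(\alpha,\beta)$ is $f'(t_k)$ for the last $t_k$ that separates $(\alpha,\beta)$, and it is $0$ if there is none. Let $\mathbf t$ be uniformly distributed on $I^m$. Given that it exists, this last point is uniformly distributed between $\alpha$ and $\beta$. So the mean of $\xi_{\mathbf t}(\alpha,\beta)$ is
$$\xi^{(m)}(\alpha,\beta)=\Big(1-\Big(1-\frac{|\alpha-\beta|}{|I|}\Big)^m\Big)f^{[1]}(\alpha,\beta),\quad\alpha,\beta\in I.$$
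The functional $\xi\mapsto\tau(W^*T_\xi(V))$ is integration against a finite complex measure. By Fubini's theorem, $|\tau(W^*T_{\xi^{(m)}}(V))|\leq(p^*-1)\|V\|_p$. It remains to let $m\to\infty$.
\end{proof}

\section{Commuting tuples}

Let $\mathbf A$ be a commuting self-adjoint $d$-tuple in $\M$. We regard $\mathcal H=L_2(\M)^d$ as a real Hilbert space, with $\langle v,w\rangle=\re\sum_j\tau(v_j^*w_j)$. Elements of $\M$ act on it componentwise. Put
$$N(v)=\|v\|_c+\|v\|_r\in[0,\infty],\qquad\mathcal Lv=\varepsilon v+\sum_j[A_j,[A_j,v]].$$
The quantities $\|v\|_c$ and $\|v\|_r$ are the $L_1$-norms of $v$ viewed as a column and as a row in $\M\otimes M_d$. Hence $N$ is sublinear, lower semicontinuous and invariant under conjugation by unitaries of $\M$.

\begin{lem}\label{tuple lem}
Let $x\in\mathcal H$ with $N(x)<\infty$, and let $h,\varepsilon>0$. There exist $g,v\in\mathcal H$ and projections $e_c,e_r\in\M$ such that $x=g+\mathcal Lv$, $v=e_rv=ve_c$ and
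$$\|g\|_{\mathcal H}^2\leq hN(x),\qquad\tau(e_c)+\tau(e_r)\leq N(x)/h.$$
\end{lem}
\begin{proof}
The operator $\mathcal L$ is bounded and self-adjoint, and $\mathcal L\geq\varepsilon$. So the convex functional $\frac12\langle\mathcal Lv,v\rangle-\langle x,v\rangle+hN(v)$ has a minimiser $v$. For $g=x-\mathcal Lv$, minimality gives
\begin{equation}\label{subgrad}
\langle g,w-v\rangle\leq h(N(w)-N(v)),\quad w\in\mathcal H.
\end{equation}
By sublinearity, $\langle g,w\rangle\leq hN(w)$ for all $w$, with equality for $w=v$.

Suppose that $k\in\mathcal H$ satisfies
\begin{equation}\label{aligned}
|\langle k,UvU^*\rangle|\leq\langle k,v\rangle\quad\text{for every unitary }U\in\M.
\end{equation}
Then $s\mapsto\langle k,e^{isA_j}ve^{-isA_j}\rangle$ has a maximum at $0$, where its second derivative is $-\langle k,[A_j,[A_j,v]]\rangle$. Hence $\langle k,\mathcal Lv\rangle\geq0$, that is, $\langle k,g\rangle\leq\langle k,x\rangle$. The choice $k=g$ satisfies \eqref{aligned} and gives $\|g\|_{\mathcal H}^2\leq\langle g,x\rangle\leq hN(x)$.

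Next, let $|v|=(\sum_jv_j^*v_j)^{1/2}$, let $\eta>0$ and put $k=v\max\{|v|,\eta\}^{-1}$. As a column, $k$ has modulus $|k|=\min\{|v|/\eta,1\}$. Therefore $\langle k,v\rangle=\int\mu(k)\mu(v)$, and \eqref{aligned} follows from \eqref{rearr}. Thus $\langle k,g\rangle\leq\langle k,x\rangle\leq\|x\|_c$.

The element $w=v-\eta k$ is $v$ multiplied on the right by a positive contraction which is a function of $|v|$. Hence $\|w\|_r\leq\|v\|_r$ and $\|w\|_c=\|v\|_c-\eta\tau(|k|)$. By \eqref{subgrad},
$$h\tau(|k|)\leq\langle k,g\rangle\leq\|x\|_c.$$
Letting $\eta\downarrow0$ gives $h\tau(e_c)\leq\|x\|_c$, where $e_c$ is the support of $|v|$. The same argument for rows gives $h\tau(e_r)\leq\|x\|_r$, where $e_r$ is the support of $\sum_jv_jv_j^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tuple thm}]
For $\varepsilon\geq0$, define $T^\varepsilon:\mathcal H\to L_2(\M)$ by
$$T^\varepsilon(w)=\sum_jT_{\xi_j}(w_j),\qquad\xi_j(\alpha,\beta)=\frac{(f(\alpha)-f(\beta))(\alpha_j-\beta_j)}{\varepsilon+|\alpha-\beta|^2},$$
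with $\xi_j(\alpha,\alpha)=0$. Since $\sum_j|\xi_j|^2\leq1$, these maps are contractions, and $T^\varepsilon\to T^0$ strongly. We have $x_j\in L_1(\M)\cap\M\subset L_2(\M)$, so Lemma \ref{extension} gives $T^0(x)=[f(\mathbf A),B]$.

For $\varepsilon>0$, Lemma \ref{tuple lem} yields
$$T^\varepsilon(x)=T^\varepsilon(g)+[f(\mathbf A),u],\qquad u=\Big(\sum_jA_jv_j\Big)e_c-e_r\Big(\sum_jv_jA_j\Big).$$
Here $\rk(u)\leq N(x)/h$. Taking $h=\sqrt2\,t$, we obtain
$$n(t,T^\varepsilon(x))\leq\frac{hN(x)}{t^2}+\frac{2N(x)}h=\frac{2\sqrt2\,N(x)}t.$$
The first assertion follows from Lemma \ref{counting}(iv). For the second, apply the first in $\M\otimes M_2$ to $A_j=X_j\oplus Y_j$ and $B=1\otimes e_{12}$.
\end{proof}

\section{Lipschitz estimates and optimality of the constants}

The $2\times2$ matrix argument just used does not preserve self-adjointness, so it cannot be combined with \eqref{main2}. We replace it by a dilation based on the arcsine law. Let $P_m\in M_m$ be the rank one projection with all entries $1/m$. We identify the corner of $\M\otimes M_m$ given by $1\otimes P_m$ with $\M$.

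\begin{lem}\label{arcsine}
Let $X,Y\in\M$ be self-adjoint with $V=X-Y\in L_2(\M)$, and let $f$ be Lipschitz. There exist self-adjoint $A_m\in\M\otimes M_m$ such that
$$(1\otimes P_m)\,T^{A_m,A_m}_{f^{[1]}}(V\otimes P_m)\,(1\otimes P_m)\to f(X)-f(Y)\quad\text{in }L_2(\M).$$
\end{lem}
\begin{proof}
Let $d\nu(s)=\pi^{-1}(s(1-s))^{-1/2}ds$ on $[0,1]$. Every Lipschitz function $F$ on $[0,1]$ satisfies
\begin{equation}\label{arcsine id}
\iint F^{[1]}(s,t)\,d\nu(s)\,d\nu(t)=F(1)-F(0).
\end{equation}
Indeed, the moments $\nu_j$ of $\nu$ have generating function $(1-z)^{-1/2}$. Hence $\sum_{i+j=k-1}\nu_i\nu_j=1$ for $k\geq1$, which is \eqref{arcsine id} for $F(s)=s^k$. The Bernstein polynomials of a general $F$ converge to it uniformly and have bounded Lipschitz constants, so dominated convergence applies. By duality, \eqref{arcsine id} also holds for $L_2(\M)$-valued Lipschitz functions.

Take $F(s)=f(Y+sV)-f(Y)$. This function is Lipschitz into $L_2(\M)$, by Lemma \ref{extension} with $p=2$, $A=(Y+sV)\oplus(Y+tV)$ and $B=1\otimes e_{12}$. Put $s_k=\sin^2(\pi k/2m)$ and
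$$A_m=\sum_{k=1}^m(Y+s_kV)\otimes e_{kk},\qquad B_m=\frac1m\sum_{k\neq l}\frac{1\otimes e_{kl}}{s_k-s_l}.$$
Then $V\otimes P_m-[A_m,B_m]=m^{-1}V\otimes1$ has $L_2$-norm $m^{-1/2}\|V\|_2$. By Lemma \ref{extension}, $T^{A_m,A_m}_{f^{[1]}}(V\otimes P_m)-[f(A_m),B_m]$ therefore has $L_2$-norm tending to $0$. The compression of $[f(A_m),B_m]$ by $1\otimes P_m$ is
$$\frac1{m^2}\sum_{k,l}F^{[1]}(s_k,s_l).$$
The map $\theta\mapsto\sin^2(\pi\theta/2)$ sends Lebesgue measure on $[0,1]$ to $\nu$, and $F^{[1]}$ is bounded and continuous off the diagonal. By dominated convergence, these sums tend in $L_2(\M)$ to the integral in \eqref{arcsine id}, which is $f(X)-f(Y)$.
\end{proof}

\begin{thm}\label{final}
Let $f:\mathbb{R}\to\mathbb{C}$ be Lipschitz, let $A,X,Y\in\M$ be self-adjoint, let $B\in\M$ and let $1<p<\infty$. The following estimates hold whenever their right-hand sides are finite.
\begin{enumerate}[{\rm(i)}]
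\item We have
$$\|[f(A),B]\|_p\leq(p^*-1)\|f'\|_\infty\|[A,B]\|_p,$$
$$\|f(X)-f(Y)\|_p\leq(p^*-1)\|f'\|_\infty\|X-Y\|_p.$$
\item Let $\|f'-c\|_\infty\leq R$ for some $c\in\mathbb{C}$ with $|c|\leq R$. Then
$$\|[f(A),B]\|_{1,\infty}\leq2\sqrt2R\|[A,B]\|_1,\quad\|f(X)-f(Y)\|_{1,\infty}\leq2\sqrt2R\|X-Y\|_1,$$
and, with $B=B^*$ in the first inequality,
$$\|[f(A),B]\|^\circ_{1,\infty}\leq2R\|[A,B]\|_1,\quad\|f(X)-f(Y)\|^\circ_{1,\infty}\leq2R\|X-Y\|_1.$$
\item If $\M=B(H)$, $f$ is real and $k$ is odd, then
$$\lambda_k(f(X)-f(Y))\leq\frac2{k+1}\|f'\|_\infty\|X-Y\|_1.$$
\end{enumerate}
\end{thm}

In (ii) one can always take $R=\|f'\|_\infty$, and for real monotone $f$ one can take $R=\frac12\|f'\|_\infty$. By Lemma \ref{counting}(ii), this gives \eqref{eigen} and its monotone version.

\begin{proof}
By \eqref{main3}, $T_{f^{[1]}}$ extends to $L_p(\M)$, and by density the extension satisfies the hypothesis of Lemma \ref{extension}. This gives the first estimate in (i). The second is the case $A=X\oplus Y$, $B=1\otimes e_{12}$.

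For (ii), normalise $R=1$ and put $f_0(t)=f(t)-ct$. Let $V=i[A,B]\in(L_1\cap L_2)(\M)$. Lemma \ref{extension} gives $i[f(A),B]=cV+T_{f_0^{[1]}}(V)$, so the commutator estimates follow from Proposition \ref{weak prop}. Now let $V=X-Y$. By Lemma \ref{arcsine}, $f(X)-f(Y)$ is an $L_2$-limit of compressions of
$$c\,V\otimes P_m+T^{A_m,A_m}_{f_0^{[1]}}(V\otimes P_m).$$
The operator $V\otimes P_m$ is self-adjoint and has $L_1$-norm $\|V\|_1$. Compression increases neither $n$ nor $n^\circ$, so Proposition \ref{weak prop} and Lemma \ref{counting}(iv) give the Lipschitz estimates.

For (iii), let $\|f'\|_\infty=1$ and $k=2j+1$. The same argument transfers Proposition \ref{weak prop}(iii) to $y=f(X)-f(Y)$. If $0<t<\lambda_k(y)$, then
$$2j+1\leq n^\circ(t,y)\leq j+\frac{\|V\|_1^2}{(j+1)t^2},$$
and hence $t\leq\|V\|_1/(j+1)$.
\end{proof}

It remains to prove the lower bounds. Let $a_1,\dots,a_m$ be distinct real numbers, and let $b_1,\dots,b_m$ be real numbers with $|b_i-b_j|\leq|a_i-a_j|$. Form a matrix with off-diagonal entries $(b_i-b_j)/(a_i-a_j)$ and arbitrary diagonal entries in $[-1,1]$. We call such matrices, and their limits, {\it admissible}. The entrywise product is denoted by $\circ$.

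\begin{lem}\label{gluing}
\begin{enumerate}[{\rm(i)}]
\item If $L$ is admissible and $V$ is a self-adjoint matrix, then $L\circ V$ is a limit of matrices $t^{-1}(f(A+tV)-f(A))$, with $t>0$, $A=A^*$, $f$ real and $\|f'\|_\infty\leq1$.
\item Let $L_1,\dots,L_k$ be admissible and let $\zeta\in[-1,1]$. The matrix $[L_1,\dots,L_k]_\zeta$ with diagonal blocks $L_j$ and all other entries equal to $\zeta$ is admissible.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the given matrices come from data $(a_i,b_i)$. For $0<\theta<1$ there is a real $C^1$ function $f$ with $\|f'\|_\infty\leq1$, $f(a_i)=\theta b_i$ and $f'(a_i)=\theta L_{ii}$. For $A={\rm diag}(a_i)$, the derivative of $f(A+tV)$ at $t=0$ is $\theta L\circ V$, by the Daleckii--Krein formula \cite[Theorem V.3.3]{Bhatia}. Letting $\theta\uparrow1$ proves (i).

In (ii) we may assume that $|\zeta|<1$. Translate the data of $L_j$ by $js(1,\zeta)$. The slopes within each block do not change, and the slopes between blocks tend to $\zeta$ as $s\to\infty$.
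\end{proof}

\begin{proof}[Proof of Theorems \ref{weak thm} and \ref{strong thm}]
The upper bounds were proved in Proposition \ref{weak prop}, Section 4 and Theorem \ref{final}(i). The proof of Theorem \ref{final} passes from double operator integrals to Lipschitz estimates without changing the constant. So it suffices to bound the constants in the Lipschitz estimates from below. By Lemma \ref{gluing}(i), we may test on pairs $V$ and $L\circ V$ with $L$ admissible. Let $J_m$ be the $m\times m$ matrix of ones.

{\bf The constant $2$.} The matrix $K_m=2-J_m=[1,\dots,1]_{-1}$ is admissible. For $m=k+1$ and $V=J_m$, we have $\lambda_k(K_m\circ V)=2$ and $\|V\|_1=k+1$. Thus Theorem \ref{final}(iii) is sharp. By Lemma \ref{counting}(ii), the constant in \eqref{main2} is at least $2k/(k+1)$ for every $k$.

{\bf The bound $36/17$.} Take the $9\times9$ matrices
$$L=\big[[K_4,K_4]_{1/2},\,0\big]_1,\qquad V=vv^*,\quad v=(1,\dots,1,2^{-1/2}),$$
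so that $\|V\|_1=17/2$. Vectors of sum zero supported in one of the two blocks of size four give the eigenvalue $2$ of $L\circ V$ six times. The vector $(1,1,1,1,-1,-1,-1,-1,0)$ has eigenvalue $-4$. On the remaining plane, with orthonormal basis $8^{-1/2}(1,\dots,1,0)$ and $(0,\dots,0,1)$, the matrix acts as
$$\begin{pmatrix}0&2\\2&0\end{pmatrix}.$$
So all nine singular values are at least $2$, and $\|L\circ V\|_{1,\infty}\geq18=\frac{36}{17}\|V\|_1$.

{\bf The constant $p^*-1$.} As in \cite{CMPS}, the lower bound comes from scalar martingales. Given signs $\zeta_1,\dots,\zeta_m$, put $L_0=0\in M_1$ and $L_k=[L_{k-1},L_{k-1}]_{\zeta_k}$. Index the rows and columns of $L_m$ by the subsets of $\{1,\dots,m\}$. Its $(S,S')$ entry is then $\zeta_{\max(S\triangle S')}$ for $S\neq S'$.

Let $\phi$ be a real mean zero function on $\{-1,1\}^m$, with Walsh coefficients $\hat\phi(S)$. The symmetric matrix $V_\phi=(\hat\phi(S\triangle S'))_{S,S'}$ has the values of $\phi$ as its eigenvalues. Moreover $L_m\circ V_\phi=V_\psi$, where $\psi$ is the transform of the Paley--Walsh martingale of $\phi$ by the signs $\zeta_k$. Hence $C_p\geq\|\psi\|_p/\|\phi\|_p$. By Burkholder's theorem, the supremum of these ratios over $m$, $\phi$ and the signs is $p^*-1$; see \cite{Burk} and \cite[Chapter 4]{HNVW}.
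\end{proof}

\end{document}
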